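\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\renewcommand\labelenumi{(\roman{enumi})}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand\g{\mathfrak{g}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Pro{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\F{\mathcal{F}}
\newcommand\M{\mathcal{M}}
\newcommand\calP{\mathcal{P}}
\newcommand\calO{\mathcal{O}}
\newcommand\calH{\mathcal{H}}
\newcommand\calI{\mathcal{I}}
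\newcommand\calS{\mathcal{S}}
\newcommand\one{\mathbf{1}}
\newcommand\bn{\mathbf{n}}
\newcommand\bm{\mathbf{m}}
\newcommand\eu{\mathrm{e}}
\newcommand\dd{\mathop{}\!\mathrm{d}}
\renewcommand\epsilon{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\title[Random walks with stationary increments]{Random walks with stationary increments on homogeneous spaces and generic points on fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a random walk on a finite volume quotient of a simple Lie group whose increments form an arbitrary stationary ergodic process with a finite first moment.
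If the process expands Grassmannians conditionally on its past, we show that almost every trajectory either equidistributes or returns to its starting point with positive frequency.
No mixing or renewal structure is needed.
This settles a question of Prohaska--Sert: their theorem on Markov chains extends to Gibbs measures, its literal extension to ergodic processes is false, and the statement above is the corrected form.
The proof classifies the invariant measures that depend only on the past, by means of their tangent measures.
As an application, almost every point for an ergodic measure of positive dimension on a self-similar subset of the line is normal for the continued fraction expansion.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
In this introduction, $G$ is a connected non-compact simple real Lie group with Lie algebra $\g$, $\Gamma$ is a lattice in $G$, and $m_X$ is the Haar probability measure on $X=G/\Gamma$.
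A $G$-valued process $(Y_n)_n$ moves a point $x_0\in X$ along the trajectory
\begin{align*}
(g_nx_0)_n,\qquad g_n=Y_n\dotsm Y_1.
\end{align*}
We ask when this trajectory \emph{equidistributes}, that is, when $\frac1n\sum_{j<n}\delta_{g_jx_0}\to m_X$.
Our aim is an answer that assumes no form of independence between the increments.

\subsection{I.I.D.\ and Markov Random Walks}
For i.i.d.\ increments, equidistribution was established by Benoist--Quint~\cite{BQ1,BQ3} under a Zariski density assumption, and by Simmons--Weiss~\cite{SW} for certain walks on parabolic subgroups.
Prohaska--Sert~\cite{PS} found a hypothesis covering both cases.
Call a non-zero decomposable element of $\g^{\wedge k}$, $1\le k\le\dim\g-1$, a \emph{pure vector}.
A process is \emph{uniformly expanding on Grassmannians} if for every pure vector $v$, almost surely,
\begin{align}\label{exp}
\liminf_{n\to\infty}\tfrac1n\log\norm{g_nv}>0,
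\end{align}
where $G$ acts through the adjoint representation.
Using the measure classification of Eskin--Lindenstrauss~\cite{EL}, they treated expanding i.i.d.\ walks with exponential moments, and a renewal argument then gave their main result.

\begin{theorem}[Prohaska--Sert {\cite[Theorem~1.4]{PS}}]\label{thm:PS}
Suppose that the increments form an irreducible Markov chain on a finite subset of $G$, that they are uniformly expanding on Grassmannians, and that the trajectory of each point is almost surely infinite.
Then the trajectory of each point almost surely equidistributes.
\end{theorem}

In \cite[\S1.2.1]{PS} they ask whether this remains true for Gibbs measures of H\"older potentials and, more generally, for stationary ergodic increments.

The i.i.d.\ theory has advanced a good deal since.
Prohaska--Sert--Shi~\cite{PSS} allow intermediate orbit closures, B\'enard--de Saxc\'e~\cite{BdS} need only a first moment in the semisimple case, and B\'enard--He~\cite{BH} remove the Ces\`aro average from convergence in law and obtain rates.
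There are also analogues for random diffeomorphisms~\cite{BEFR,BZ}.
For a general driving process, the closest result known to us is the theorem of Brown--Rodriguez Hertz~\cite{BRH} on skew products with two-dimensional fibers, which does not apply to $G/\Gamma$.

\subsection{Stationary Random Walks}
Let $(Y_n)_{n\in\Z}$ be stationary.
We call $(Y_n)_{n\le0}$ its \emph{past}.

\begin{definition}
The process is \emph{conditionally expanding} if, for almost every past, the conditional law of $(Y_n)_{n\ge1}$ is uniformly expanding on Grassmannians.
\end{definition}

For i.i.d., irreducible finite-state Markov and Gibbs increments this is equivalent to uniform expansion on Grassmannians.
The following is our main result.

\begin{theorem}\label{thm:main}
Let $(Y_n)_n$ be a stationary ergodic process in $G$ that is conditionally expanding and satisfies $\E\log\norm{\Ad(Y_1)^{\pm1}}<\infty$.
Then for every $x_0\in X$, almost surely, exactly one of the following holds:
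\begin{enumerate}
\item the trajectory $(g_nx_0)_n$ equidistributes towards $m_X$, or
\item the set $\{n\ge 0 : g_nx_0=x_0\}$ has positive density.
\end{enumerate}
\end{theorem}

Thus the walk started at $x_0$ equidistributes almost surely if and only if $\frac1n\sum_{j<n}\Pro[g_jx_0=x_0]\to0$.

Theorem~\ref{thm:main} departs from the wording of Theorem~\ref{thm:PS} in two places, and both changes are forced, already for finitely valued processes in $\SL_2(\R)$.
Unconditional expansion is not enough, even for a trajectory that never visits a point twice (Example~\ref{ex:sturm}).
Infinite trajectories are not enough either, even under conditional expansion (Example~\ref{ex:rotation}).

Behind Theorem~\ref{thm:main} is a classification statement, which takes the place of the classification of stationary measures.

\begin{theorem}\label{thm:class_intro}
Let $(Y_n)_n$ be as in Theorem~\textup{\ref{thm:main}}.
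Let $\nu_0$ be a probability measure on $X$ that is a measurable function of the past, and let $\nu_1$ be the same function of $(Y_{n+1})_{n\le0}$.
If $Y_1\nu_0=\nu_1$ and $\nu_0$ is non-atomic almost surely, then $\nu_0=m_X$ almost surely.
\end{theorem}

\subsection{Gibbs and Finite Energy Increments}
For Gibbs measures, Theorem~\ref{thm:PS} survives unchanged, and the hypothesis on infinite trajectories can be made at one point at a time.

\begin{corollary}\label{cor:gibbs}
Let $\calS\subset G$ be finite.
Suppose that the law of $(Y_n)_n$ is the Gibbs measure of a H\"older potential on $\calS^\Z$, or on an irreducible one-step subshift of finite type in $\calS^\Z$, and that $(Y_n)_n$ is uniformly expanding on Grassmannians.
Then for every $x_0\in X$, almost surely, the trajectory of $x_0$ is finite or equidistributes.
\end{corollary}

In the Zariski dense case, no dynamical hypothesis has to be checked for a much larger class.
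A stationary process on $\calS$ has \emph{finite energy} if, conditionally on all the other increments, $Y_0$ almost surely takes each value in $\calS$ with positive probability.
No lower bound on these probabilities is required.

\begin{theorem}\label{thm:energy}
Let $\calS\subset G$ be a finite set generating a subgroup $G_\calS$ such that $\Ad(G_\calS)$ is Zariski dense in $\Ad(G)$.
Let $(Y_n)_n$ be a stationary ergodic process on $\calS$ with finite energy.
Then for every $x_0\in X$ with infinite $G_\calS$-orbit, the trajectory of $x_0$ almost surely equidistributes.
\end{theorem}

\subsection{Applications to Diophantine Approximation on Fractals}
Let $(\phi_e)_{e\in E}$ be a finite family of contracting similarities of $\R^m$.
We impose no separation condition.
For $\omega\in E^\Z$ put
\begin{align*}
\Pi(\omega)=\lim_{n\to\infty}\phi_{\omega_1}\dotsm\phi_{\omega_n}(0).
\end{align*}
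A point of $\R^m$ is \emph{of generic type} if the associated diagonal orbit in the space of lattices equidistributes (see~\S\ref{sec:fractals}).
Such points are well approximable and not Dirichlet improvable, and for $m=1$ their continued fraction expansions are normal, meaning that blocks of digits occur with the frequencies given by the Gauss measure~\cite{SW}.
Under an irreducibility assumption, $\Pi_*\Pro$-almost every point is of generic type when $\Pro$ is Bernoulli~\cite{SW} or Markov~\cite{PS}.
For Bernoulli measures there is now even a Khintchine theorem~\cite{BHZ}.
We treat all ergodic measures.

\begin{theorem}\label{thm:fractal}
Let $\Pro$ be an ergodic shift-invariant probability measure on $E^\Z$.
Suppose that, with positive probability, the conditional law of $\Pi$ given $(\omega_n)_{n\le0}$ is not carried by an affine hyperplane.
Then $\Pi_*\Pro$-almost every point is of generic type.
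The hypothesis holds whenever $\Pi_*\Pro$ has lower Hausdorff dimension greater than $m-1$.
\end{theorem}

For a Markov or Gibbs measure on a graph directed system, the hypothesis is the irreducibility of the system.
The threshold $m-1$ is sharp, as Lebesgue measure on the unit cube of a coordinate hyperplane shows.

\begin{corollary}\label{cor:timesb}
Let $b\ge2$ be an integer and $\mu$ an ergodic invariant measure of positive entropy for $x\mapsto bx \bmod 1$.
Then $\mu$-almost every number has a normal continued fraction expansion.
\end{corollary}

For these measures, Einsiedler--Fishman--Shapira~\cite{EFS} showed that almost every expansion contains every finite block.
The corollary is a counterpart for the Gauss map of Host's theorem, in the form given to it by Hochman--Shmerkin~\cite{HS}.

\subsection{The Method}
A general stationary process has no renewal times, so we cannot reduce to the i.i.d.\ case.
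(Gibbs measures do admit a regenerative representation~\cite{La}, which we do not use.)
Instead we prove Theorem~\ref{thm:class_intro} directly, without using the classifications in~\cite{BQ1,EL}.

We magnify $\nu_0$ around typical points and obtain a random measure $\eta$ on $\g$.
Its law is equivariant under the walk and invariant under dilations, so that two commuting dynamics are now present.
An entropy argument shows that $\eta$ is an exact product along the Oseledets splitting.
This splitting depends on the future, whereas $\eta$ does not, and a measure that is a product in two different ways has translation symmetries.
Pushing these symmetries to macroscopic size produces unipotent invariance, and the theorems of Ratner and Mozes--Shah conclude.

Several of these ideas have precedents.
Distributions of tangent measures and their Palm property are due to M\"orters--Preiss~\cite{MP} and Hochman~\cite{Ho}, building on work of Furstenberg and Z\"ahle, and they are applied to equidistribution in~\cite{HS}.
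Our product structure is an analogue of the product lemma of Einsiedler--Katok~\cite{EK} and of the asymptotic product structure in~\cite{BPS,BL}.
Comparing different futures and expanding a small displacement is the principle of the drift arguments in~\cite{BQ1,EL}.
Starting from positive dimension and improving on it is the plan followed in~\cite{BH}.
Our results are qualitative, and we do not address intermediate orbit closures, so in these two respects more is known for i.i.d.\ walks.

\subsection*{Terminology, Notation, Conventions}
From now on, $G$ may have finitely many connected components, $\g$ is simple of dimension $d$, and $X=G/\Gamma$ is connected.
We write $gv$ for the adjoint action on $\g$ and its exterior powers, $\norm g=\norm{\Ad g}$, and $N(g)=\max(\norm g,\norm{g^{-1}})$.
Note that $\abs{\det\Ad g}=1$.
A scalar product on $\g$ gives open balls $B_r\subset\g$, a right-invariant Riemannian metric on $G$, and a metric on $X$.
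For these metrics, left multiplication and conjugation by $g$ are $N(g)$-Lipschitz.
The space of probability measures on a Polish space $Z$, with the weak topology, is $\calP(Z)$.

Let $E$ be a Polish space, $Y\colon E\to G$ a continuous coding map, $\Omega=E^\Z$, and $(T\omega)_n=\omega_{n+1}$.
We fix an ergodic $T$-invariant probability measure $\Pro$ and put $Y_n=Y(\omega_n)$, assuming throughout that $\E\log N(Y_1)<\infty$.
The introduction is the case $E=G$.
For $n\ge0$ let $g_n=Y_n\dotsm Y_1$ and $g_{-n}=(g_n\circ T^{-n})^{-1}$.
For a word $w=e_1\ldots e_n$ let $g_w=Y(e_n)\dotsm Y(e_1)$.
The $\sigma$-algebra generated by $(\omega_j)_{j\le n}$ is $\F_n$, and $\Pro_\omega$ is the conditional measure of $\Pro$ given $\F_0$.
Conditional expansion is the following condition.
\begin{enumerate}
\item[(E)] For $\Pro$-a.e.\ $\omega$ and every pure vector $v$, \eqref{exp} holds $\Pro_\omega$-almost surely.
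\end{enumerate}

\section{Expansion and Recurrence}\label{sec:rec}
In this section we make (E) uniform and use it to keep the walk away from infinity, and pairs of trajectories away from each other.
Condition (E) is assumed from~\S\ref{subsec:unif} until the end of~\S\ref{sec:class}.

\subsection{Adapted Measures}
Let $Z$ be a Polish space with a continuous $G$-action, and let $S(\omega,z)=(T\omega,Y_1z)$.
We call $\nu\in\calP(\Omega\times Z)$ \emph{adapted} if it is $S$-invariant and has the form $\int\delta_\omega\otimes\nu_\omega\dd\Pro(\omega)$ with $\omega\mapsto\nu_\omega$ measurable for $\F_0$.
These are the invariant Markov measures of~\cite{Cr}.
Invariance amounts to $\nu_{T\omega}=Y_1\nu_\omega$.
An invariant measure with marginal $\Pro$ is adapted if and only if
\begin{align}\label{adapted}
\int\bigl(f-\E[f|\F_0]\bigr)(\omega)\,\varphi(z)\dd\nu(\omega,z)=0
\end{align}
for all bounded $f$ depending on finitely many coordinates and all bounded continuous $\varphi$.
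Countably many pairs $(f,\varphi)$ suffice.

\begin{lemma}\label{lem:adapted}
Almost every ergodic component of an adapted measure is adapted.
If $Z$ is compact and $\Psi\in L^1(\Pro;C(Z))$, we also have the following.
\begin{enumerate}
\item The adapted measures form a compact set, on which $\nu\mapsto\nu(\Psi)$ is continuous.
\item Let $z_n\colon\Omega\to Z$ be $\F_0$-measurable.
Almost surely, the sequence $\frac1n\sum_{j<n}\delta_{S^j(\omega,z_n(\omega))}$ is relatively compact and its limit points are adapted.
Along any subsequence converging to some $\nu$, the integrals of $\Psi$ converge to $\nu(\Psi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $\sigma$-algebras $\mathcal G_n=\F_n\otimes\mathcal B_Z=S^{-n}\mathcal G_0$, $n\ge0$, increase to the Borel $\sigma$-algebra.
For an invariant set $A$, the distance in $L^2(\nu)$ from $\one_A$ to the $\mathcal G_n$-measurable functions is independent of $n$ and tends to $0$.
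So $A\in\mathcal G_0$ modulo $\nu$.
The integrand in \eqref{adapted} has conditional expectation $0$ given $\mathcal G_0$, hence \eqref{adapted} holds for almost every ergodic component.
These components have marginal $\Pro$ because $\Pro$ is ergodic.

Let $Z$ be compact, and choose bounded continuous $\Psi_k$ such that $\E\sup_z\abs{\Psi-\Psi_k}\to0$.
On the compact set of measures with marginal $\Pro$ we have $\nu(\Psi_k)\to\nu(\Psi)$ uniformly.
The same applies to the integrands in \eqref{adapted}, and (i) follows.

In (ii), the marginals on $\Omega$ converge almost surely to $\Pro$.
This gives relative compactness, and the limit points are $S$-invariant.
Birkhoff's theorem for $\sup_z\abs{\Psi-\Psi_k}$ gives the last assertion.
It remains to verify \eqref{adapted}.
If $f$ is $\F_l$-measurable with $l\ge1$, then $(f-\E[f|\F_0])(T^j\omega)\varphi(g_jz_n)$ is bounded, $\F_{j+l}$-measurable, and centered given $\F_j$.
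As in Breiman's law of large numbers, we split the indices $j<n$ into residue classes modulo $l$ and obtain martingale differences.
By the Azuma--Hoeffding inequality and the Borel--Cantelli lemma, their averages tend to $0$ almost surely.
\end{proof}

\subsection{Uniformity of Expansion}\label{subsec:unif}
The next statement adapts an argument of Furstenberg--Kifer~\cite{FK}; compare \cite[Proposition~2.4]{PS}.

\begin{proposition}\label{prop:unif}
There is $\kappa\in(0,1]$ such that the functions
\begin{align*}
p_n(\omega)=\sup_{v\ \mathrm{pure}}\Pro_\omega\bigl[\norm{g_nv}<\eu^{\kappa n}\norm v\bigr]
\end{align*}
satisfy $\E p_n\to0$.
\end{proposition}
\begin{proof}
Let $Z$ be the compact space of lines spanned by pure vectors, and $\Psi(\omega,\R v)=\log(\norm{Y_1v}/\norm v)$.
Under an adapted measure $\nu$, the variables $\omega$ and $\R v$ are conditionally independent given $\F_0$.
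By (E), the Birkhoff averages of $\Psi$ therefore have a positive limit $\nu$-a.e., so $\nu(\Psi)>0$.
By Lemma~\ref{lem:adapted}(i) there is $\kappa\in(0,1]$ with $\nu(\Psi)\ge2\kappa$ for all adapted $\nu$.

The probability defining $p_n$ is lower semicontinuous in $v$, so the supremum can be taken over a countable set.
Choose $\F_0$-measurable unit vectors $v_n$ for which this probability is at least $p_n/2$.
By Lemma~\ref{lem:adapted}(ii), $\liminf\frac1n\log\norm{g_nv_n}\ge2\kappa$ almost surely.
Hence $\E p_n\le2\Pro[\norm{g_nv_n}<\eu^{\kappa n}]\to0$.
\end{proof}

Put $\Lambda=1+\E\log N(Y_1)$, $c=\kappa/d^2$ and $C=\Lambda+2$.
Let $\ell_n=\frac1n\sum_{j=1}^n\log N(Y_j)$ and $q_n=\ell_n\one_{\ell_n>\Lambda}$.
The ergodic theorem in $L^1$ gives $\E q_n\to0$.

\subsection{Height Functions}
Let $X_1=X$ and $X_2=\{(x,y)\in X^2:x\ne y\}$.
We use logarithmic versions of the height functions in~\cite{EM,BQrec}, an idea taken from~\cite{BdS}.

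\begin{lemma}\label{lem:height}
For $i=1,2$ there is a continuous function $f\colon X_i\to[0,\infty)$, proper if $i=1$ and equal to $\log^+(1/\dist(x,y))$ if $i=2$, with the following properties.
\begin{enumerate}
\item $\abs{f(gz)-f(z)}\le\log N(g)$ for all $g$ and $z$.
\item For every large $n$ and every compact $K\subset X$ there is $R$ as follows.
Let $f(z)\ge R$, and if $i=2$ let the first coordinate of $z$ lie in $K$.
Then one can attach to $z$, measurably, at most $d$ pure vectors such that $f(gz)\le f(z)-cn$ whenever $\log N(g)\le\Lambda n$ and $g$ stretches each of them by a factor of at least $\eu^{\kappa n}$.
\end{enumerate}
For $i=1$ the number $R$ does not depend on $K$.
\end{lemma}
\begin{proof}
For $i=2$, property (i) is clear.
If $x\in K$ and $R$ is large, then $y=\exp(v)x$ with $v$ very small, and $\dist(gx,gy)$ is within a factor $2$ of $\norm{gv}$ for all $g$ with $\log N(g)\le\Lambda n$.
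We attach $v$ to $(x,y)$.

For $i=1$, take $f=0$ if $X$ is compact.
Otherwise we claim that there is a $\Gamma$-invariant discrete closed set $\mathcal W$ of pure vectors such that
\begin{align*}
f(h\Gamma)=\max\Bigl(0,\ \max_{w\in\mathcal W}\frac{-\log\norm{hw}}{k(d-k)}\Bigr),\qquad k=\deg w,
\end{align*}
is proper and has the following property.
For every $L$, once $f(h\Gamma)$ is large enough, the vectors $hw$ whose term is within $L$ of the maximum span at most one line in each degree.
Given this, (i) is clear.
For (ii), take $L=(\Lambda+1)n$ and attach these lines.
Their terms drop by at least $cn$, while the other terms rise by at most $\Lambda n$.

To prove the claim we may pass to the adjoint group, since $X$ is a finite cover of $\Ad(G)/\Ad(\Gamma)$ \cite[Lemma~6.1]{BQrec}.
In real rank one, let $\mathcal W$ consist of the $\Gamma$-orbits of volume vectors of the unipotent radicals belonging to the finitely many cusps.
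By the reduction theory of Garland--Raghunathan~\cite{GR} (see also~\cite{KW}), $\mathcal W$ is discrete and closed, $f$ is proper, and there is $\epsilon>0$ such that each set $h\mathcal W$ contains at most one vector of norm less than $\epsilon$, up to sign.

In higher rank, $\Gamma$ is arithmetic~\cite{Ma}.
It thus preserves a lattice $\g_\Z\subset\g$ of covolume one, and $h\Gamma\mapsto h\g_\Z$ is a proper map to the space of lattices.
Let $\mathcal W$ consist of the volume vectors of the subgroups of $\g_\Z$ of rank $1,\dots,d-1$.
Properness of $f$ is Mahler's criterion.
Suppose that two subgroups $\Delta,\Delta'$ of $h\g_\Z$ of rank $k$ have terms at least $f-L$ and span different subspaces.
Then $\Delta\cap\Delta'$ and $\Delta+\Delta'$ have ranks $k-j$ and $k+j$ with $j\ge1$.
The covolume inequality $\norm{\Delta\cap\Delta'}\norm{\Delta+\Delta'}\le\norm\Delta\norm{\Delta'}$ gives
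\begin{align*}
2k(d-k)(f-L)\le\bigl(2k(d-k)-2j^2\bigr)f,
\end{align*}
so that $f\le d^2L$.
\end{proof}

Fix $n,K,R$ as in (ii).
Along a trajectory $z_j=g_jz_0$ in $X_i$, write $f_j=f(z_j)$, and let $x_j$ be the first coordinate of $z_j$.
Let $\xi_j=1$ if vectors are attached to $z_j$ and $g_n(T^j\omega)$ stretches one of them by less than $\eu^{\kappa n}$, and let $\xi_j=0$ otherwise.
Put
\begin{align*}
\zeta_j=\xi_j+q_n(T^j\omega)+\one_{x_j\notin K},
\end{align*}
omitting the last term for $i=1$.
Since $\zeta_j$ is either $0$ or at least $1$, the lemma gives
\begin{align}
f_{j+n}-f_j&\le\Lambda n+n\zeta_j&&\text{always},\label{drift1}\\
f_{j+n}-f_j&\le-cn+Cn\zeta_j&&\text{if }f_j\ge R.\label{drift2}
\end{align}

\subsection{Recurrence and Positive Dimension}
\begin{proposition}\label{prop:rec}
For every $\epsilon>0$ there are a compact set $K\subset X$ and $r>0$ such that, for all $\F_0$-measurable $x,y\colon\Omega\to X$, the following holds almost surely.
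The set $\{j:g_jx\notin K\}$ has upper density at most $\epsilon$, and if $x\ne y$, so does $\{j:\dist(g_jx,g_jy)<r\}$.
\end{proposition}
\begin{proof}
Let $f'_j=\max(f_j,R+\Lambda n)$ and $R'=R+\Lambda n+n$.
By \eqref{drift1} and \eqref{drift2},
\begin{align*}
f'_{j+n}-f'_j\le-cn\one_{f_j\ge R'}+Cn\zeta_j.
\end{align*}
Summing over $j$ and using $f'_j\ge0$, we see that the upper density of $\{j:f_j\ge R'\}$ is at most $\frac Cc\limsup_J\frac1J\sum_{j<J}\zeta_j$.
Now $\xi_j$ is $\F_{j+n}$-measurable and $\E[\xi_j|\F_j]\le d\,p_n\circ T^j$.
We apply the martingale law of large numbers along residue classes modulo $n$, and then Birkhoff's theorem.
It follows that the upper limit is at most $d\,\E p_n+\E q_n$, plus the upper density of $\{j:x_j\notin K\}$ if $i=2$.
Taking $n$ large proves the first assertion.
The first assertion, applied with a smaller $\epsilon$, then gives the second.
\end{proof}

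There need not be any large deviation estimate for $\Pro$.
We get around this by restricting to a set of typical pasts that does not depend on the second point.

\begin{proposition}\label{prop:dim}
Let $\nu$ be an adapted measure on $\Omega\times X$ such that $\nu_\omega$ is almost surely non-atomic.
Then, on a set of $(\omega,x)$ of positive $\nu$-measure,
\begin{align*}
\liminf_{r\to0}\frac{\log\nu_\omega(B(x,r))}{\log r}>0.
\end{align*}
\end{proposition}
\begin{proof}
We work with the adapted measure $\nu^{(2)}$ on $\Omega\times X_2$ with fibers $\nu_\omega\otimes\nu_\omega$.
Then $(f_j)_{j\in\Z}$ is stationary.
Let $\mathcal G_j$ be generated by $\F_j$ and $z_j$.
These $\sigma$-algebras increase with $j\in\Z$, the variable $\xi_j$ is $\mathcal G_{j+n}$-measurable, and $\E[\xi_j|\mathcal G_j]\le d\,p_n\circ T^j$.

Put $\theta=c/(4C)$ and $\epsilon=4^{-1/\theta}$.
Choose $n$ and $K$ so that the function $\psi(\omega,x)=q_n(\omega)+\one_{x\notin K}+\one_{d\,p_n(\omega)>\epsilon}$ has $\nu(\psi)\le\theta/2$.
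By the maximal ergodic inequality, the set
\begin{align*}
\mathcal T=\Bigl\{(\omega,x):\sum_{i=1}^k\psi(S^{-in}(\omega,x))\le\theta k\text{ for all }k\ge1\Bigr\}
\end{align*}
has $\nu(\mathcal T)\ge\frac12$.
Let $\xi'_j=\xi_j\one_{d\,p_n\circ T^j\le\epsilon}$, so that $\zeta_j\le\xi'_j+\psi\circ S^j$ and $\E[\xi'_j|\mathcal G_j]\le\epsilon$.
A union bound shows that the event $A_k=\{\sum_{i=1}^k\xi'_{-in}\ge\theta k\}$ has probability at most $2^k\epsilon^{\theta k}=2^{-k}$.

Fix $l\ge1$, and consider a point with $(\omega,x)\in\mathcal T$ that lies in no $A_k$ with $k\ge l$.
Then for all $k$,
\begin{align*}
Cn\sum_{i=1}^k\zeta_{-in}\le\tfrac12cn\max(k,l).
\end{align*}
If $f_{-kn}\ge R$ for all $k\ge1$, then \eqref{drift2} yields $f_{-kn}\to\infty$, which is a null event by Poincar\'e recurrence.
Otherwise let $k\ge1$ be minimal with $f_{-kn}<R$.
Applying \eqref{drift1} to the block starting at $-kn$ and \eqref{drift2} to the later blocks gives
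\begin{align*}
f_0\le R+\Lambda n-cn(k-1)+\tfrac12cn\max(k,l)\le R+Cn+nl.
\end{align*}
With $r_l=\eu^{-R-Cn-nl}$, we have shown that $\int_{\mathcal T}\nu_\omega(B(x,r_l))\dd\nu\le2^{1-l}$.
By the Borel--Cantelli lemma, almost every point of $\mathcal T$ satisfies $\nu_\omega(B(x,r_l))\le(2/3)^l$ for all large $l$.
\end{proof}

\section{Tangent Measures}\label{sec:tangent}
We now study adapted measures at small scales.
After constructing the distribution of their tangent measures in~\S\ref{subsec:magn} and~\S\ref{subsec:limit}, we prove the product structure in~\S\ref{subsec:product} and deduce translation invariance in~\S\ref{subsec:transl}.

\subsection{Magnification}\label{subsec:magn}
Let $\mathfrak o\subset\g$ be the set of $v$ for which $\ad v$ has spectral radius at most $1$.
It is closed, symmetric and $G$-invariant, and $\exp$ is injective on it.
We assume the scalar product scaled so that $B_2\subset\mathfrak o$, the map $\exp$ is $2$-bi-Lipschitz on $B_2$, and $\exp(B_r)$ contains the ball of radius $r/2$ about the identity for $r\le2$.

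A measure $\sigma\in\calP(X)$ lifts to a right $\Gamma$-invariant Radon measure $\tilde\sigma$ on $G$.
For $x=h\Gamma$ let $\sigma_x(A)=\tilde\sigma(Ah)$, and define a Radon measure on $\g$ by
\begin{align*}
\eta_{\sigma,x,t}(A)=\sigma_x\bigl(\exp(\mathfrak o\cap\eu^{-t}A)\bigr).
\end{align*}
We drop $\sigma$ from the notation when it is fixed.
We have $\sigma_{ux}(A)=\sigma_x(Au)$ for $u\in G$, and
\begin{align}\label{equivariance}
\eta_{g\sigma,gx,t}=g\,\eta_{\sigma,x,t}.
\end{align}
The measure induced by $\tilde\sigma\otimes\tilde\sigma$ on the quotient of $G\times G$ by the diagonal copy of $\Gamma$ is symmetric in the two factors.
For non-negative measurable $h$, and with $y=\exp(\eu^{-t}v)x$, this reads
\begin{align}\label{swap}
\iint h(x,v)\dd\eta_{x,t}(v)\dd\sigma(x)=\iint h(y,-v)\dd\eta_{x,t}(v)\dd\sigma(x).
\end{align}

Let $A\subset\g$ be bounded and symmetric, $r\le1$ and $t\ge0$.
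By \eqref{swap},
\begin{align*}
\int\frac{\eta_{x,t}(A)}{\eta_{x,t}(B_r)}\dd\sigma(x)=\int\!\!\int_A\frac{\dd\eta_{x,t}(v)}{\eta_{y,t}(B_r)}\dd\sigma(x).
\end{align*}
Partition $\exp(\eu^{-t}A)$ into pieces of diameter less than $r\eu^{-t}/2$.
If $\exp(\eu^{-t}v)$ lies in the piece $P$, then $\eta_{y,t}(B_r)\ge\sigma_x(P)$.
Hence the inner integral is at most the number of pieces.
As conjugation by $g$ is $N(g)$-Lipschitz, we obtain constants $C_k$, independent of $\sigma$, $g$ and $t\ge0$, with
\begin{align}\label{moments}
\int\frac{\eta_{x,t}(B_k)}{\eta_{x,t}(B_{1/k})}\dd\sigma\le C_k\quad(k\ge1),\qquad
\int\frac{\eta_{x,t}(gB_2)}{\eta_{x,t}(B_1)}\dd\sigma\le C_0N(g)^d.
\end{align}

Fix a continuous radial non-increasing function $\chi$ with $\one_{B_1}\le\chi\le\one_{B_2}$.
Let $\M$ be the space of Radon measures on $\g$ whose support contains $0$, modulo positive scalars.
With the normalization $\eta(\chi)=1$ and the vague topology, it is a Polish space on which $\GL(\g)$ acts continuously.
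Let $Q_{\sigma,t}\in\calP(\M)$ be the law of $\eta_{x,t}$ when $x$ has law $\sigma$.

For any constants $M_k$, the set of $\eta\in\M$ with $\eta(B_k)\le M_k\eta(\overline B_{1/k})$ for all $k$ is compact.
It follows that
\begin{align*}
\mathcal K=\Bigl\{Q\in\calP(\M):\int\frac{\eta(B_k)}{\eta(\overline B_{1/k})}\dd Q(\eta)\le C_k\text{ for all }k\ge1\Bigr\}
\end{align*}
is compact and convex.
It contains all $Q_{\sigma,t}$ with $t\ge0$.

The following is a version of the Palm property from~\cite{MP,Ho}.
For later use we carry along a test function.
For a measure $\eta$ and a function $\Phi$ on $\g$, write $\eta^v(A)=\eta(A+v)$ and $\Phi^v=\Phi(\cdot+v)$.

\begin{lemma}\label{lem:transport}
Let $\sigma\in\calP(X)$, let $\Phi_j$ be continuous functions on $X$, and let $\tau_j\in\calP([0,\infty))$ give mass tending to $0$ to each bounded set.
Suppose that the law of
\begin{align*}
\bigl(\eta_{x,t},\ v\mapsto\Phi_j(\exp(\eu^{-t}v)x)\bigr)\in\M\times C(\g)
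\end{align*}
under $\sigma\otimes\tau_j$ converges to a probability measure $\hat Q$.
Then for every Borel function $h\ge0$ that is homogeneous of degree $-1$ in $\eta$,
\begin{align}\label{transport}
\iint h(\eta,\Phi,v)\dd\eta(v)\dd\hat Q=\iint h(\eta^v,\Phi^v,-v)\dd\eta(v)\dd\hat Q.
\end{align}
\end{lemma}
\begin{proof}
Let $\chi_R=\chi(\cdot/R)$.
By approximation, it is enough to treat $h=H(\eta/\eta(\chi_R),\Phi,v)/\eta(\chi_R)$ for all $R$ and all bounded continuous $H$ vanishing where $\norm v\ge R/3$.
For $\norm v<R/3$, both $\eta(\chi_R)$ and $\eta^v(\chi_R)$ are at least $\eta(B_{R/3})$.
So both inner integrals in \eqref{transport} are bounded continuous functions of $(\eta,\Phi)$.

Before passing to the limit, \eqref{swap} gives \eqref{transport} exactly, except that the pair $(\eta^v,\Phi^v)$ is replaced by the pair at the point $y$.
On any given bounded set and for large $t$, the pair at $y$ is the pullback of the pair at $x$ under
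\begin{align*}
w\mapsto\eu^t\log\bigl(\exp(\eu^{-t}w)\exp(\eu^{-t}v)\bigr).
\end{align*}
As $t\to\infty$, these maps and their inverses converge to $w\mapsto w+v$ and $w\mapsto w-v$, locally uniformly in $(v,w)$.
Thus the replacement changes the inner integral by an amount that is bounded for large $t$ and tends to $0$ uniformly while $(\eta,\Phi)$ stays in a compact set.
Since the laws are tight, the claim follows.
\end{proof}

Following the terminology of~\cite{Ho}, we call $Q\in\mathcal K$ a \emph{fractal distribution} if it is invariant under the dilations $\eta\mapsto\eu^t\eta$, acting through $\GL(\g)$, and satisfies \eqref{transport} for functions $h(\eta,v)$.

For $Q\in\mathcal K$ and a function $\psi$ with $\one_{B_r}\le\psi\le\one_{B_R}$ for some $r,R>0$, put
\begin{align*}
F_Q(\psi)=\int\log\frac{\eta(\chi)}{\eta(\psi)}\dd Q(\eta).
\end{align*}
We identify sets with their indicator functions.
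The definition of $\mathcal K$ makes the integrand uniformly integrable, so $F_Q(\psi)$ is continuous in $Q\in\mathcal K$ when $\psi$ is continuous.
It is decreasing in $\psi$.
If $Q$ is dilation invariant, then $\log(\eta(\psi)/\eta(\chi))$ has the same mean before and after dilating.
Consequently there is $\delta(Q)\ge0$, independent of $\psi$, with
\begin{align}\label{homog}
F_Q(\psi\circ\eu^t)=F_Q(\psi)+t\,\delta(Q)\qquad(t\in\R).
\end{align}
In particular, $\abs{F_Q(\psi)-F_Q(\psi')}\le t\,\delta(Q)$ whenever $\psi\circ\eu^{t}\le\psi'\le\psi\circ\eu^{-t}$.

\subsection{The Limit Distribution}\label{subsec:limit}
\begin{proposition}\label{prop:limit}
Let $\nu$ be an adapted measure on $\Omega\times X$ with almost surely non-atomic fibers.
There are measures $\tau_j$, each a convex combination of the uniform distributions on intervals $[0,N]$ with $N\ge j$, such that
\begin{align*}
Q_\omega=\lim_{j\to\infty}\int Q_{\nu_\omega,t}\dd\tau_j(t)
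\end{align*}
exists almost surely.
The limit is an $\F_0$-measurable fractal distribution, and
\begin{enumerate}
\item $\delta(Q_\omega)>0$ with positive probability,
\item almost surely, $F_{Q_\omega}(\chi\circ g_n(\omega))=o(\abs n)$ as $n\to\pm\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
Embed $\mathcal K$ affinely and homeomorphically in $\ell^2$.
The maps $\omega\mapsto\frac1N\int_0^NQ_{\nu_\omega,t}\dd t$ form a bounded sequence in $L^2(\Pro;\ell^2)$.
Weak compactness and Mazur's lemma give convex combinations that converge almost surely.
The limit is $\F_0$-measurable.
It is dilation invariant because the $\tau_j$ are asymptotically translation invariant, and it satisfies \eqref{transport} by Lemma~\ref{lem:transport}.

Let $b_t(\omega,x)=\log\eta_{\nu_\omega,x,t}(\chi)$, which is non-increasing in $t$.
Then
\begin{align*}
\delta(Q_\omega)=\lim_j\iint(b_t-b_{t+1})\dd\tau_j(t)\dd\nu_\omega(x),\qquad
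\frac1N\int_0^N(b_t-b_{t+1})\dd t\ge\frac{b_1-b_N}N\ge0.
\end{align*}
So (i) follows from Fatou's lemma and Proposition~\ref{prop:dim}.

By \eqref{equivariance}, $b_t\circ S=\log\eta_{\nu_\omega,x,t}(\chi\circ Y_1)$.
We apply the second bound in \eqref{moments} to $\nu_\omega$ with $g=Y_1^{-1}$, and to $\nu_{T\omega}$ with $g=Y_1$.
Jensen's inequality gives
\begin{align*}
\int\abs{b_t-b_t\circ S}\dd\nu_\omega\le\log\bigl(2C_0N(Y_1)^d\bigr).
\end{align*}
Thus $b_t-b_t\circ S$ is an integrable coboundary for $\nu$, and so has integral $0$.
Its integral against $\nu_\omega$ is $F_{Q_{\nu_\omega,t}}(\chi\circ Y_1)$.
By dominated convergence, $\omega\mapsto F_{Q_\omega}(\chi\circ Y_1)$ is integrable with mean $0$.
Finally, \eqref{equivariance} gives $Q_{T\omega}=Y_1Q_\omega$.
Hence $F_{Q_\omega}(\chi\circ g_n)$, $n\in\Z$, are the Birkhoff sums of this function, and (ii) follows.
\end{proof}

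\subsection{Product Structure}\label{subsec:product}
The next proposition involves no random walk.

\begin{proposition}\label{prop:product}
Let $Q$ be a fractal distribution and $D$ a diagonalizable endomorphism of $\g$, with eigenvalues $\lambda_1>\dots>\lambda_s$ and eigenspaces $V_1,\dots,V_s$.
Suppose that $F_Q(\chi\circ\eu^{tD})=o(\abs t)$ as $t\to\pm\infty$.
Then $Q$-almost every $\eta$ is a product $\eta_1\otimes\dots\otimes\eta_s$ of Radon measures on the $V_i$.
The local dimension $\delta_i(\eta)$ of $\eta_i$ at $0$ exists and is at most the dimension of the span of $\supp\eta_i$, and
\begin{align}\label{balance}
\int\sum_i\delta_i\dd Q=\delta(Q),\qquad\int\sum_i\lambda_i\delta_i\dd Q=0.
\end{align}
\end{proposition}
\begin{proof}
We identify $\g$ with $\R^d$ using a basis of eigenvectors of $D$.

\emph{Step 1: the origin is a typical point of a random box.}
Let $P$ be a box, let $u$ be uniform in $P$ and independent of $\eta$, and let $\theta=\theta(\eta,u)$ be the normalized restriction of $\eta^{-u}$ to $P$.
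We claim that the conditional law of $u$ given $\theta$ is $\theta$.
For a test function $\Psi\ge0$, apply \eqref{transport} to
\begin{align*}
h(\eta,v)=\frac1{\abs P}\int_P\one_P(u+v)\frac{\Psi(\theta(\eta,u),u+v)}{\eta(P-u)}\dd u.
\end{align*}
The left side is $\E\int\Psi(\theta,u')\dd\theta(u')$.
On the right side we use $\theta(\eta^v,u)=\theta(\eta,u-v)$, substitute $u$ for $u-v$, and integrate over $v$.
The result is $\E\Psi(\theta,u)$, as claimed.

\emph{Step 2: a submodular function.}
In each coordinate, choose a random nested sequence of partitions of $\R$ into intervals of length $2^{-n}$, $n\in\Z$, with translation invariant law.
We make these choices independently of each other and of $\eta$.
For $\bn\in\Z^d$ this gives a partition $\mathcal D_\bn$ into boxes with sides $2^{-n_1},\dots,2^{-n_d}$.
Let $P_\bn$ be the box containing $0$; the position of $0$ in it is uniform.
Put
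\begin{align*}
H(\bn)=\E\log\frac{\eta(P_0)}{\eta(P_\bn)}=\E F_Q(P_\bn)-\E F_Q(P_0).
\end{align*}
Write $\one=(1,\dots,1)$, and $\one_J$ for the indicator vector of a set $J$ of coordinates.
As $P_{\bn+\one}$ has the law of $\frac12P_\bn$, \eqref{homog} gives $H(\bn+\one)=H(\bn)+\delta(Q)\log2$.
Let $B_\bn=\prod_j[-2^{-n_j},2^{-n_j}]$.
Then $\rho B_\bn\subset P_\bn\subset B_\bn$ for a random $\rho$ whose law does not depend on $\bn$ and satisfies $\E\abs{\log\rho}<\infty$.
Therefore
\begin{align}\label{HF}
H(\bn)=F_Q(B_\bn)+O(1).
\end{align}

By Step 1, for $\bm\ge\bn$ the difference $H(\bm)-H(\bn)$ is the expected Shannon entropy of $\mathcal D_\bm$ for the normalized restriction of $\eta$ to $P_\bn$.
Hence, for arbitrary $\bm$ and $\bn$, the quantity
\begin{align*}
H(\bm)+H(\bn)-H(\bm\vee\bn)-H(\bm\wedge\bn)
\end{align*}
is the expected mutual information of $\mathcal D_\bm$ and $\mathcal D_\bn$ inside $P_{\bm\wedge\bn}$.
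In particular, it is non-negative.

\emph{Step 3: the mutual information vanishes.}
Let $\Delta(\bn)=H(\bn)+H(-\bn)$.
This function is unchanged by adding $\one$ to $\bn$, and it vanishes at $0$.
Applying Step 2 to the pairs $(\bn,l\one)$ and $(-\bn,-l\one)$ gives
\begin{align}\label{cut}
\Delta(\bn)\ge\Delta(\bn\vee l\one)+\Delta(\bn\wedge l\one)\qquad(l\in\Z).
\end{align}
Moreover, for $k\ge1$,
\begin{align*}
\Delta(k\one_J)=H(k\one_J)+H(k\one_{J^c})-H(k\one)\ge0
\end{align*}
is the expected mutual information, inside $P_0$, between the first $k$ binary digits of the coordinates in $J$ and those of the remaining coordinates.

Let $J_i$ be the set of coordinates belonging to $V_1\oplus\dots\oplus V_i$.
For $t>0$, let $\bn$ have the entry $k\lfloor t\lambda_i\rfloor$ in the coordinates of $V_i$.
Using \eqref{cut} at all multiples $l$ of $k$, we get
\begin{align*}
\Delta(\bn)\ge\sum_{i<s}\bigl(\lfloor t\lambda_i\rfloor-\lfloor t\lambda_{i+1}\rfloor\bigr)\Delta(k\one_{J_i}).
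\end{align*}
By \eqref{HF} and the hypothesis, the left side is $o(t)$.
So $\Delta(k\one_{J_i})=0$ for all $k$ and $i$.
This says that the restriction of $\eta$ to $P_0$ is almost surely a product over $V_1,\dots,V_s$.
By dilation invariance the same holds on the boxes $P_{-k\one}$, which almost surely exhaust $\g$.
Hence $\eta$ is a product.

\emph{Step 4: dimensions.}
The function $\log(\eta_i(B_1)/\eta_i(B_{\eu^{-t}}))$ is an integrable additive cocycle over the dilation flow, monotone in $t$.
By Birkhoff's theorem $\delta_i$ exists, and the cocycle has mean $t\int\delta_i\dd Q$ for every $t\in\R$.
For $B=\prod_i(B_1\cap V_i)$ we thus have
\begin{align*}
F_Q(\eu^{-tD}B)-F_Q(B)=t\int\sum_i\lambda_i\delta_i\dd Q,
\end{align*}
and similarly with the identity in place of $D$.
This gives \eqref{balance}.

A Radon measure on a $k$-dimensional space has upper local dimension at most $k$ almost everywhere.
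Let $\mathcal N$ be the set of product measures violating the asserted bound on $\delta_i$.
Then for every $\eta$ we have $\eta^v\notin\mathcal N$ for $\eta$-a.e.\ $v$.
Applying \eqref{transport} to $h=\one_{\mathcal N}(\eta)\chi(v)/\eta(\chi)$ yields $Q(\mathcal N)=0$.
\end{proof}

\subsection{Translation Invariance}\label{subsec:transl}
By Oseledets' theorem there are exponents $\lambda_1>\dots>\lambda_s$ and, almost surely, a splitting $\g=\bigoplus_iV_i(\omega)$ such that $\frac1n\log\norm{g_nv}\to\lambda_i$ as $n\to\pm\infty$ for non-zero $v\in V_i(\omega)$.
We have $\sum_i\lambda_i\dim V_i=0$, and $\lambda_1>0$ by (E).
Let $D_\omega$ act on $V_i(\omega)$ as $\lambda_i$, and put
\begin{align*}
U(\omega)=\bigoplus_{\lambda_i>0}V_i(\omega),\qquad W(\omega)=\bigoplus_{\lambda_i\le0}V_i(\omega).
\end{align*}
The space $U(\omega)$ consists of the vectors exponentially contracted by $g_{-n}$, so it is $\F_0$-measurable.
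The operator $\Ad(g_n)\eu^{-nD_\omega}$ has determinant $\pm1$ and norm at most $\eu^{o(\abs n)}$, hence its inverse also has norm at most $\eu^{o(\abs n)}$.
Two consequences follow.
First, the volume of a $D_\omega$-invariant subspace $L$ grows at the exponential rate $\tr(D_\omega|_L)$.
Second, by Proposition~\ref{prop:limit}(ii) and \eqref{homog}, Proposition~\ref{prop:product} applies to $Q_\omega$ and $D_\omega$.

Let $\calI_\omega\subset\M$ be the closed set of measures invariant under translation by $U(\omega)$.

\begin{proposition}\label{prop:transl}
In the setting of Proposition~\textup{\ref{prop:limit}}, we have $Q_\omega(\calI_\omega)>0$ with positive probability.
\end{proposition}
\begin{proof}
Let $I=I(\eta)$ be the closed group of all $v$ such that $\eta^v$ is proportional to $\eta$.
The distance from $0$ to the set of points of $I$ outside its identity component is positive, and its law under $Q_\omega$ is dilation invariant.
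So this distance is almost surely infinite, and $I$ is a subspace.
By Birkhoff's theorem for the dilation flow, $\eta(B_r)$ grows at most polynomially in $r$.
This forces the proportionality constants to be $1$, so $\eta$ is $I$-invariant.

Write $\eta=\bigotimes_i\eta_i$ along the Oseledets splitting.
Then $I=\bigoplus_iI_i$, where $I_i=I\cap V_i$ preserves $\eta_i$.
With $L_i$ denoting the span of $\supp\eta_i$, we have $I_i\subset L_i$ and $\dim I_i\le\delta_i\le\dim L_i$.
The subspace
\begin{align*}
L(\omega,\eta)=I+\bigoplus_{\lambda_i\le0}L_i
\end{align*}
therefore satisfies
\begin{align}\label{trace}
\tr(D_\omega|_L)=\sum_{\lambda_i>0}\lambda_i\dim I_i+\sum_{\lambda_i\le0}\lambda_i\dim L_i\le\sum_i\lambda_i\delta_i.
\end{align}

We claim that $L$ does not depend on the future.
Fix a typical $\omega$ and a $Q_\omega$-typical $\eta$.
Since $Q_\omega$ and $U=U(\omega)$ are $\F_0$-measurable, Fubini's theorem shows that $\eta$ is a product along $U\oplus W(\omega')$ for $\Pro_\omega$-a.e.\ $\omega'$.
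Consider two such splittings $U\oplus W$ and $U\oplus W'$, with factors $\eta_U,\eta_W$ and $\eta'_U,\eta_{W'}$.
Write $W'=\{w+Aw:w\in W\}$ with $A\colon W\to U$ linear.

We disintegrate $\eta$ along the cosets $U+w$.
Up to scalars, the conditional measure is $\eta_U$ according to the first splitting, and the translate of $\eta'_U$ by $Aw$ according to the second.
These two measures are thus proportional for $\eta_W$-a.e.\ $w$.
The set of such $w$ is closed, so it contains $\supp\eta_W$ and in particular $0$.
It follows that $Aw\in I$ for all $w\in\supp\eta_W$.
Since $\supp\eta_{W'}=\{w+Aw:w\in\supp\eta_W\}$, the spans of $\supp\eta_W$ and $\supp\eta_{W'}$ agree modulo $I$.
This proves the claim.

We can therefore apply (E) to $L$.
It gives $\tr(D_\omega|_L)>0$ almost surely on the event $L\notin\{0,\g\}$, while the trace is $0$ on the complementary event.
By \eqref{balance}, the right side of \eqref{trace} has mean $0$.
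We conclude that, almost surely, $L\in\{0,\g\}$ and $\sum_i\lambda_i\delta_i=0$.

If $L=0$, then $\delta_i=0$ whenever $\lambda_i\le0$, and hence $\delta_i=0$ for all $i$.
By Proposition~\ref{prop:limit}(i) and \eqref{balance}, this cannot happen almost surely.
So with positive probability $L=\g$, and then $U\subset I$.
\end{proof}

\section{Measure Classification and Equidistribution}\label{sec:class}
We return from $\g$ to $X$ and prove Theorems~\ref{thm:main} and~\ref{thm:class_intro}, in the slightly more general form of Theorems~\ref{thm:class} and~\ref{thm:equi}.
A \emph{unipotent flow} is a subgroup $\exp(\R u)$ with $u\ne0$ and $\ad u$ nilpotent.

\subsection{Unipotent Invariance}
\begin{proposition}\label{prop:unip}
Let $\nu$ be an adapted measure on $\Omega\times X$ with almost surely non-atomic fibers.
Then, with positive probability, there is a non-zero measure $\rho\le\nu_\omega$ that is invariant under a unipotent flow.
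\end{proposition}
\begin{proof}
The set $\mathcal N$ of measures in $\calP(X)$ that dominate no such $\rho$ is Borel, since its complement is a countable union of closed sets.
Suppose that $\nu_\omega\in\mathcal N$ almost surely.
Choose increasing compact sets $\mathcal C_M\subset\mathcal N$ with $\Pro[\nu_\omega\in\mathcal C_M]\to1$.
By Proposition~\ref{prop:transl} we can fix a typical $\omega$ with $\beta=Q_\omega(\calI_\omega)>0$.
Write $\sigma=\nu_\omega$, $U=U(\omega)$ and $\calI=\calI_\omega$.

\emph{Step 1: choice of scales.}
For $t>0$, let $n(t)$ be the least $n\ge1$ with $\norm{g_n}\ge\eu^t$.
Call $t$ \emph{good} if $n=n(t)$ satisfies $\nu_{T^n\omega}\in\mathcal C_M$ and $\log N(Y_n)\le M$.
We have $n(t)/t\to1/\lambda_1$, and the set $\{t:n(t)=n\}$ has length at most $\log N(Y_n)$.
By Birkhoff's theorem, the upper density of the $t$ that are not good is at most
\begin{align*}
\lambda_1^{-1}\,\E\bigl[\log N(Y_0)\,;\ \nu_\omega\notin\mathcal C_M\text{ or }\log N(Y_0)>M\bigr].
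\end{align*}
We fix $M$ so that this is less than $\beta/2$.

Let $\mathcal U_i$ be the open $1/i$-neighborhood of $\calI$ in $\M$.
For each $i$ we have $\liminf_j\int Q_{\sigma,t}(\mathcal U_i)\dd\tau_j(t)\ge\beta$.
Hence there are good $t_i\to\infty$ with $Q_{\sigma,t_i}(\mathcal U_i)\ge\beta/3$.
Passing to a subsequence, $Q_{\sigma,t_i}$ converges to some $Q'$, and $\beta'=Q'(\calI)>0$.
Choose $\epsilon_i\to0$ so slowly that the sets
\begin{align*}
A_i=\{x\in X:\dist(\eta_{x,t_i},\calI)<\epsilon_i\}
\end{align*}
satisfy $\sigma(A_i)\to\beta'$.

\emph{Step 2: the limit measure.}
Let $h_i=g_{n(t_i)}$, so that $\eu^{t_i}\le\norm{h_i}\le\eu^{t_i+M}$.
As $g_n$ does not expand $W(\omega)$ exponentially, $\norm{h_i}$ is comparable to the norm of its restriction to $U$.
So there are bounded $w_i\in U$ such that the $u_i=\eu^{-t_i}h_iw_i$ are unit vectors.
Passing to a further subsequence, we may assume that
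\begin{align*}
w_i\to w,\qquad u_i\to u,\qquad h_i\sigma\to\sigma'\in\mathcal C_M,\qquad h_i(\sigma|_{A_i})\to\rho.
\end{align*}
Then $\rho\le\sigma'$ and $\rho(X)=\beta'$.
The spectral radius of $\ad u_i$ is $O(\eu^{-t_i})$, so $\ad u$ is nilpotent.

\emph{Step 3: invariance.}
Let $\varphi\colon X\to[0,1]$ be Lipschitz.
The functions
\begin{align*}
\Phi_{i,x}(v)=\varphi\bigl(h_i\exp(\eu^{-t_i}v)x\bigr)=\varphi\bigl(\exp(\eu^{-t_i}h_iv)h_ix\bigr)
\end{align*}
are equicontinuous on bounded sets.
Along a subsequence, the law of $(\eta_{x,t_i},\Phi_{i,x})$ under $\sigma$ therefore converges to some $\hat Q$, which satisfies \eqref{transport}.
Any limit of the laws under $\sigma|_{A_i}$ is dominated by $\hat Q$, is carried by $\{\eta\in\calI\}$, and has mass $\beta'$.
It is thus the restriction of $\hat Q$ to this set.
For $a\in\R$ we obtain
\begin{align*}
\int\varphi(\exp(au)x)\dd\rho(x)=\lim_i\int_{A_i}\Phi_{i,x}(aw_i)\dd\sigma(x)=\int_{\eta\in\calI}\Phi(aw)\dd\hat Q.
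\end{align*}
Apply \eqref{transport} to $h=\one_\calI(\eta)\Phi(aw)\chi(v-aw)/\eta(\chi)$.
Since each $\eta\in\calI$ is invariant under translation by $aw$, this gives
\begin{align*}
\int_{\eta\in\calI}\Phi(aw)\dd\hat Q
&=\int_{\eta\in\calI}\int\frac{\Phi(v+aw)\chi(v+aw)}{\eta^v(\chi)}\dd\eta(v)\dd\hat Q\\
&=\int_{\eta\in\calI}\int\frac{\Phi(v)\chi(v)}{\eta^v(\chi)}\dd\eta(v)\dd\hat Q.
\end{align*}
The last expression does not depend on $a$.
So $\rho$ is invariant under $\exp(\R u)$, contradicting $\sigma'\in\mathcal N$.
\end{proof}

\subsection{Classification of Adapted Measures}
Let $\calH\subset\calP(X)$ be the set of measures that are invariant and ergodic under some unipotent flow.
We need two facts about it.
\begin{itemize}
\item (Ratner~\cite{Ra}) Each $\mu\in\calH$ is the invariant measure on a closed orbit of a connected closed subgroup $H_\mu$.
\item (Mozes--Shah \cite[Theorem~1.1, Corollary~1.1]{MS}) The set $\calH$ is closed in $\calP(X)$.
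If $\mu_i\to\mu$ in $\calH$, there are $h_i\to1$ in $G$ with $\supp\mu_i\subset h_i\supp\mu$ for all large $i$.
\end{itemize}
Write $\dim\mu$ and $\vol\mu$ for the dimension and the Riemannian volume of $\supp\mu$, and let $\calH_k=\{\mu\in\calH:\dim\mu\ge k\}$.
Then $\calH_1=\calH$ and $\calH_d\subset\{m_X\}$.
By the second fact, $\calH_k$ is closed.
Moreover, if $\mu_i\to\mu$ in $\calH_k$ and $\dim\mu=k$, then $\supp\mu_i=h_i\supp\mu$ for large $i$.
Hence the sets $\{\dim\mu=k,\ \vol\mu<M\}$ are open in $\calH_k$.
Finally, if $v_\mu$ is a unit volume vector of the Lie algebra of $H_\mu$, then $\vol(g\mu)=\norm{gv_\mu}\vol\mu$.

\begin{definition}
A \emph{finite random orbit} is an $\F_0$-measurable finite set $\calO(\omega)\subset X$ such that the uniform measures on $\calO(\omega)$ are the fibers of an ergodic adapted measure $\nu^\calO$.
\end{definition}

\begin{theorem}\label{thm:class}
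Assume \textup{(E)}.
Every ergodic adapted measure $\nu$ on $\Omega\times X$ is either $\Pro\otimes m_X$ or $\nu^\calO$ for a finite random orbit $\calO$.
\end{theorem}
\begin{proof}
The function $\nu_\omega(\{x\})$ is $S$-invariant, hence $\nu$-a.e.\ constant.
If the constant is positive, then $\nu$ comes from a finite random orbit.
So assume that the fibers are non-atomic.

By Proposition~\ref{prop:unip} and ergodic decomposition, for a set of $\omega$ of positive probability there is a non-zero measure $\pi$ on $\calH_1$ with $\int\mu\dd\pi(\mu)\le\nu_\omega$.
Fix a typical $\omega$ in this set.
We show that if such a measure $\pi$ exists on $\calH_k$ with $k<d$, then one exists on $\calH_{k+1}$.

By (E) and Fubini's theorem, $\Pro_\omega$-a.e.\ $\omega'$ has the property that $\vol(g_n(\omega')\mu)\to\infty$ for $\pi$-a.e.\ $\mu$ of dimension $k$.
By Poincar\'e recurrence, we can choose such an $\omega'$ together with times $n_i\to\infty$ for which
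\begin{align*}
g_{n_i}(\omega')\nu_\omega=\nu_{T^{n_i}\omega'}\longrightarrow\nu_{\omega'}=\nu_\omega.
\end{align*}
Let $\pi_i$ be the image of $\pi$ under $g_{n_i}(\omega')$.
The barycenters of the $\pi_i$ are dominated by a convergent sequence, so they are tight, and therefore so are the $\pi_i$.
A limit point $\pi'$ is carried by $\calH_k$, has the same mass as $\pi$, and has barycenter at most $\nu_\omega$.
It gives no mass to the open sets $\{\dim\mu=k,\ \vol\mu<M\}$, so it is carried by $\calH_{k+1}$.

By induction, $\nu_\omega$ dominates a positive multiple of $m_X$.
The largest $a$ with $\nu_\omega\ge a\,m_X$ is a $T$-invariant function of $\omega$, hence a positive constant.
Thus $\nu\ge a\,\Pro\otimes m_X$, and ergodicity of $\nu$ gives $\nu=\Pro\otimes m_X$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:class_intro}}]
The random measure defines an adapted measure with non-atomic fibers, and almost all of its ergodic components are adapted.
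By Lemma~\ref{lem:countable} below, only countably many of them come from finite random orbits.
These have total weight $0$, as the fibers have no atoms.
The others equal $\Pro\otimes m_X$.
\end{proof}

\begin{lemma}\label{lem:countable}
Up to null sets, there are only countably many finite random orbits.
\end{lemma}
\begin{proof}
Consider those of cardinality at most $k$, and take $r$ from Proposition~\ref{prop:rec} with $\epsilon=1/(2k^2)$.
By ergodicity, two distinct ones $\calO,\calO'$ are almost surely disjoint.
Enumerate their points $\F_0$-measurably and apply the proposition to each pair.
Together with Birkhoff's theorem, this gives $\Pro[\dist(\calO,\calO')\ge r]\ge\frac12$.
Selecting one random point from each orbit, we obtain a uniformly separated family in the space of $X$-valued random variables with convergence in probability.
That space is separable.
\end{proof}

\subsection{Equidistribution}
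\begin{theorem}\label{thm:equi}
Assume \textup{(E)}, and let $x\colon\Omega\to X$ be $\F_0$-measurable.
Then, almost surely, either $x(\omega)\in\calO(\omega)$ for one of the countably many finite random orbits $\calO$, or $(T^n\omega,g_nx)_n$ equidistributes towards $\Pro\otimes m_X$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:adapted}(ii) to the one-point compactification of $X$.
Almost surely, every limit point $\nu$ of the empirical measures is adapted, and by Proposition~\ref{prop:rec} it is carried by $\Omega\times X$.

Let $\calO$ be a finite random orbit, let $\epsilon>0$ be rational, and take $r$ from Proposition~\ref{prop:rec}.
The function $\Psi(\omega,y)=\max(0,1-\dist(y,\calO(\omega))/r)$ is admissible in Lemma~\ref{lem:adapted}.
Almost surely on the event $x\notin\calO$, the upper limit of its averages along the trajectory is at most $\abs\calO\epsilon$.
Hence every limit point satisfies $\nu(\Psi)\le\abs\calO\epsilon$.
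As $\epsilon$ is arbitrary, $\nu$ gives no mass to $\{(\omega,y):y\in\calO(\omega)\}$.

If $x(\omega)$ lies in no $\calO(\omega)$, Theorem~\ref{thm:class} and Lemma~\ref{lem:countable} now show that almost all ergodic components of every limit point equal $\Pro\otimes m_X$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Apply Theorem~\ref{thm:equi} to the constant map $x_0$.
The restriction of $\Pro\otimes\delta_{x_0}$ to the event $x_0\in\calO$ is absolutely continuous with respect to $\nu^\calO$.
By Birkhoff's theorem, almost surely on this event the returns to $x_0$ have density $\Pro[x_0\in\calO]/\abs\calO$.
This is positive unless the event is null.
The two alternatives exclude each other because $m_X$ has no atoms.
\end{proof}

\begin{remark}
Suppose that the $Y_n$ are i.i.d.\ with law $\mu$, and that $\Pro[x_0\in\calO]>0$.
The function $p(x)=\Pro[x\in\calO]$ is summable and satisfies $p(x)=\int p(g^{-1}x)\dd\mu(g)$.
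So the set where it is maximal is finite and invariant under $\supp\mu$.
It follows that in the i.i.d.\ result \cite[Theorem~1.3]{PS}, a finite first moment can replace exponential moments.
\end{remark}

\section{Gibbs and Finite Energy Increments}\label{sec:energy}
In this section $E$ is finite, $G$ is connected and non-compact, and $\Pro$ is carried by an irreducible one-step subshift of finite type $\Sigma\subset E^\Z$.
We first show that finite random orbits lead to finite trajectories, and then verify (E) in the Zariski dense case.

We say that $\Pro$ has \emph{finite energy} on $\Sigma$ if, given the coordinates outside any finite window, every admissible way of filling the window almost surely has positive conditional probability.
For the full shift this agrees with the definition in the introduction, by changing one coordinate at a time.
In this situation, every set of full measure contains a $T$-invariant set of full measure that is \emph{saturated}, meaning closed under changing finitely many coordinates within $\Sigma$.

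\subsection{Finite Trajectories}
\begin{proposition}\label{prop:finite}
Suppose that $\Pro$ has finite energy on $\Sigma$, and let $\calO$ be a finite random orbit.
For almost every $\omega$ with $x_0\in\calO(\omega)$, the set $\{g_wx_0:\omega_0w\text{ admissible}\}$ is finite.
\end{proposition}
\begin{proof}
We may assume that $\Pro[x_0\in\calO]>0$.
By ergodicity of $\nu^\calO$, the set $\calO$ almost surely lies in the orbit of $x_0$ under the countable group generated by $Y(E)$.
So $\calO$ takes countably many values, and with probability greater than $\frac12$ it agrees with a function $\calO'$ of finitely many coordinates.
Choose an invariant saturated set $\Omega_0$ of full measure on which
\begin{itemize}
\item $\calO$ is equivariant and depends only on the past,
\item $\calO(T^j\omega)=\calO'(T^j\omega)$ for a set of $j\ge0$ of density greater than $\frac12$, and
\item $(\omega_n,\calO(T^n\omega))=(\omega_0,\calO(\omega))$ for some $n\ge1$.
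\end{itemize}
If $\omega',\omega''\in\Omega_0$ differ only in the coordinates $1,\dots,n$, then $\calO(T^j\omega')=\calO(T^j\omega'')$ for some $j\ge n$.
By equivariance this also holds for $j=n$.

Fix $\omega\in\Omega_0$, and call $w$ a \emph{loop} if $\omega_0w$ is admissible and $w$ ends in $\omega_0$.
By irreducibility, any loop can be placed in the positions $1,2,\dots$ of $\omega$ by changing finitely many positive coordinates.
Hence $g_w\calO(\omega)=g_{w'}\calO(\omega)$ for any two loops of equal length.
Some loop, say of length $n$, preserves $\calO(\omega)$.
Therefore every loop of length divisible by $n$ does.

The lengths of loops form a subgroup modulo $n$.
So every $w$ with $\omega_0w$ admissible extends, by a word $w'$ of bounded length, to a loop of length divisible by $n$.
Then $g_w\calO(\omega)=g_{w'}^{-1}\calO(\omega)$, which leaves finitely many possibilities.
\end{proof}

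\begin{proof}[Proof of Corollary~\textup{\ref{cor:gibbs}}]
A Gibbs measure is ergodic, and the ratios $\Pro[ww']/(\Pro[w]\Pro[w'])$ for admissible words $ww'$ are bounded away from $0$ and $\infty$~\cite{Bo}.
It follows that $\Pro$ has finite energy, and that on events depending on $(\omega_n)_{n\ge1}$ the measure $\Pro_\omega$ is bounded by a constant multiple of $\Pro$.
Thus uniform expansion on Grassmannians implies (E).
Now combine Theorem~\ref{thm:equi} and Proposition~\ref{prop:finite}.
\end{proof}

\subsection{Expansion from Zariski Density}
The following zero--one law holds for any ergodic $\Pro$ on $E^\Z$, and will be used again in~\S\ref{sec:fractals}.

\begin{lemma}\label{lem:01}
Let $\mathcal A$ be a family of events depending on $(\omega_n)_{n\ge1}$.
Assume that for $A\in\mathcal A$ and $e\in E$ there is $A'\in\mathcal A$ such that $A$ and $T^{-1}A'$ agree on $\{\omega_1=e\}$.
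Suppose that there is a measurable function $\gamma\ge0$, not almost surely zero, such that almost surely $\Pro_\omega(A)\le1-\gamma(\omega)$ for all $A\in\mathcal A$.
Then almost surely $\Pro_\omega(A)=0$ for all $A\in\mathcal A$.
\end{lemma}
\begin{proof}
For typical $\omega$, any $A\in\mathcal A$, and $\Pro_\omega$-a.e.\ $\omega'$, we have $\Pro_\omega[A|\F_n](\omega')\le1-\gamma(T^n\omega')$ for all $n$.
By ergodicity the right side does not tend to $1$.
By martingale convergence the left side tends to $\one_A(\omega')$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:energy}}]
Here $E=\calS$ and $\Sigma$ is the full shift.
In view of Theorem~\ref{thm:equi} and Proposition~\ref{prop:finite}, we only need to verify (E).

Let $H$ be the group generated by the elements $g_w^{-1}g_{w'}$, where $w$ and $w'$ have equal length.
We have $s^{-1}Hs\subset H$ for $s\in\calS$.
So the Zariski closure of $\Ad(H)$ is normalized by $\Ad(G)$, and all elements of $\calS$ agree modulo this closure.
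Since $G$ is simple, it follows that $\Ad(H)$ is Zariski dense.

\emph{Step 1: $\lambda_1>0$.}
Otherwise all Lyapunov exponents vanish.
By Lemma~\ref{lem:adapted} there is an adapted measure $\nu$ with fibers on the projective space of $\g$.
The measures $\nu^+_\omega=\E[\nu_\omega|(\omega_n)_{n\ge1}]$ disintegrate an invariant measure for the skew product over the one-sided shift.
Ledrappier's invariance principle (\cite{Le}, \cite[Theorem~7.2]{Vi}) states that, when the extreme exponents agree, any such disintegration satisfies $\nu^+_{T\omega}=Y_1\nu^+_\omega$.
It follows that
\begin{align*}
\E[\nu_\omega|(\omega_n)_{n>-k}]=g_k(T^{-k}\omega)\nu^+_{T^{-k}\omega}=\nu^+_\omega
\end{align*}
for all $k$, so that $\nu_\omega=\nu_\omega^+$.
Thus $\nu_\omega$ is a function of the past and also a function of the future.
Changing the coordinates $1,\dots,n$ within a saturated set changes neither $\nu_\omega$ nor $\nu_{T^n\omega}$.
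Hence $H$ preserves $\nu_\omega$.
This contradicts Furstenberg's lemma~\cite{Fu}, according to which an unbounded strongly irreducible subgroup of $\SL(\g)$ preserves no probability measure on projective space.

\emph{Step 2: words of a fixed length.}
Fix $s\in\calS$ and a degree $k$.
Let $\mathcal R_l\subset\operatorname{End}(\g^{\wedge k})$ be the span of the elements $s^{-l}g_w$, with $w$ of length $l$.
These spaces contain the identity, and $\mathcal R_{l+n}$ is spanned by $(s^{-n}\mathcal R_ls^n)\mathcal R_n$.
So they increase, and equal some $\mathcal R$ for all large $l$.
For large $n$ we get $s^{-n}\mathcal Rs^n\subset\mathcal R$, hence equality, and then $\mathcal R\mathcal R\subset\mathcal R$.
A finite-dimensional unital matrix algebra contains the inverses of its invertible elements.
Thus $\mathcal R$ contains the image of $H$, and by Zariski density that of $G$.
We can therefore fix $l$ such that, for every pure $v$, the vectors $g_wv$ with $w$ of length $l$ span the $G$-module generated by $v$.
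The action of $G$ on this module is non-trivial, because $\g$ has no non-zero proper ideal.

\emph{Step 3: expansion.}
Almost surely, the vectors of $\g^{\wedge k}$ that are not exponentially expanded by $g_n$ form a subspace, which depends only on the future.
In a non-trivial $G$-module, the norm of $g$ is bounded below by a constant times a positive power of $\norm g$.
By Step 1, the subspace thus contains no non-trivial submodule.

Let $A_v$ be the event that \eqref{exp} fails.
By Step 2, given typical coordinates outside $\{1,\dots,l\}$, some filling of this window lies outside $A_v$.
So $\Pro_\omega(A_v)\le1-\gamma(\omega)$ for all pure $v$, where
\begin{align*}
\gamma=\E\Bigl[\min_w\Pro\bigl[\omega_1\ldots\omega_l=w\,\big|\,(\omega_n)_{n\notin\{1,\dots,l\}}\bigr]\,\Big|\,\F_0\Bigr]>0.
\end{align*}
Lemma~\ref{lem:01} now gives (E).
\end{proof}

\section{Diophantine Approximation on Fractals}\label{sec:fractals}
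We deduce Theorem~\ref{thm:fractal} through the correspondence between fractals and random walks introduced in~\cite{SW}, and then give the two counterexamples announced in the introduction.

Let $G=\PGL_{m+1}(\R)$, $\Gamma=\PGL_{m+1}(\Z)$, and let $x_0\in X$ be the identity coset.
We identify the similarity $\alpha\mapsto rO\alpha+b$ of $\R^m$ with $\left(\begin{smallmatrix}rO&b\\0&1\end{smallmatrix}\right)\in G$.
Let $u_\alpha$ be the translation by $-\alpha$, let $a_t=\diag(\eu^t,\dots,\eu^t,1)$, and let $K$ be the orthogonal group of $\R^m$, which commutes with $a_t$.
A point $\alpha$ is \emph{of generic type} if $(a_tu_\alpha x_0)_{t\ge0}$ equidistributes towards $m_X$.

Define the coding map by $Y(e)=\phi_e^{-1}$.
Then $g_n$ is a similarity that sends $\Pi(\omega)$ to $\Pi(T^n\omega)$.
Therefore
\begin{align}\label{flow}
u_{\Pi(T^n\omega)}\,g_n=k_na_{t_n}u_{\Pi(\omega)}
\end{align}
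with $k_n\in K$, where $\eu^{t_n}$ is the similarity ratio of $g_n$.
The increments $t_{n+1}-t_n=t_1\circ T^n$ take finitely many values, all positive.

\subsection{Expansion}
The next lemma is a variant of the linear dynamics lemmas of Shah~\cite{Sh}.

\begin{lemma}\label{lem:linear}
Let $\mu\in\calP(E^\Z)$ be such that $\Pi_*\mu$ gives no mass to any affine hyperplane.
Then for every pure vector $v$, \eqref{exp} holds $\mu$-almost surely.
\end{lemma}
\begin{proof}
Since $\Pi$ is bounded and $a_t$ acts diagonalizably, \eqref{flow} shows that \eqref{exp} holds unless $\Pi(\omega)$ lies in
\begin{align*}
\mathcal B=\{\alpha\in\R^m:(a_tu_\alpha v)_{t\ge0}\text{ is bounded}\}.
\end{align*}
Suppose that $\Pi_*\mu(\mathcal B)>0$.
Then $\mathcal B$ is not contained in a finite union of hyperplanes.

We view $\g$ as the space of matrices modulo scalars, and identify $\alpha$ with $p=(\alpha,1)\in\R^{m+1}$.
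For a linear form $\ell$ with $\ell(p)=1$, consider the rank one projection $P=p\otimes\ell$.
Let $P_0$ be the one for which $\ell$ is the last coordinate.
In $G$ we have $\exp(-tP_0)=u_\alpha^{-1}a_tu_\alpha$, and
\begin{align*}
\exp(-tP)\exp(tP_0)=1+(1-\eu^{-t})(P_0-P)
\end{align*}
is unipotent and bounded for $t\ge0$.
Hence, for $p\in\mathcal B$ and any $\ell$, the vector $\exp(-tP)v$ stays bounded as $t\to\infty$.

Let $p_0,\dots,p_m\in\mathcal B$ be a basis of $\R^{m+1}$, with dual basis $\ell_0,\dots,\ell_m$.
The elements $p_i\otimes\ell_i$ are simultaneously diagonalizable and sum to $0$ in $\g$.
Every joint weight occurring in $v$ is non-negative on each of them, and hence zero.
So they all annihilate $v$.
Replacing $p_i$ by any $p\in\mathcal B$ with $\ell_i(p)\ne0$, we find that $p\otimes\ell_i$ annihilates $v$.
These $p$ span $\R^{m+1}$, so all of $\g$ annihilates $v$.
Then $v$ represents a non-zero proper ideal of $\g$, which is impossible.
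\end{proof}

\subsection{The Approximation Result}
\begin{proof}[Proof of Theorem~\textup{\ref{thm:fractal}}]
Apply Lemma~\ref{lem:01} to the events $\{\Pi\in\mathcal L\}$, where $\mathcal L$ is an affine hyperplane, with $\gamma(\omega)=1-\max_{\mathcal L}\Pro_\omega[\Pi\in\mathcal L]$.
The maximum is attained by compactness and upper semicontinuity, so the hypothesis says that $\gamma$ is not almost surely zero.
Hence $\Pi_*\Pro_\omega$ almost surely gives no mass to any hyperplane, and Lemma~\ref{lem:linear} gives (E).

A similarity that lies in $\Gamma$ has ratio $1$, so the trajectory of $x_0$ never visits a point twice.
By Theorem~\ref{thm:equi} and the proof of Theorem~\ref{thm:main}, $(T^n\omega,g_nx_0)_n$ almost surely equidistributes towards $\Pro\otimes m_X$.
For a $K$-invariant function $\varphi\in C_c(X)$, put
\begin{align*}
\Psi(\omega,x)=\int_0^{t_1(\omega)}\varphi(a_tu_{\Pi(\omega)}x)\dd t.
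\end{align*}
This function is bounded and continuous, with mean $\E[t_1]\,m_X(\varphi)$.
By \eqref{flow},
\begin{align*}
\Psi(T^n\omega,g_nx_0)=\int_{t_n}^{t_{n+1}}\varphi(a_tu_{\Pi(\omega)}x_0)\dd t.
\end{align*}
Since $t_n/n\to\E[t_1]$, the averages of $\varphi$ along $(a_tu_{\Pi(\omega)}x_0)_{t\ge0}$ converge to $m_X(\varphi)$.
Thus every weak* limit $\mu$ of the orbit averages satisfies $\int_Kk\mu\dd k=m_X$.
The measures $k\mu$ are $a_t$-invariant, and $m_X$ is ergodic under $a_t$ by Moore's theorem.
So $k\mu=m_X$ for almost every $k$, and hence $\mu=m_X$.

For the last assertion, suppose that the lower local dimension of $\Pi_*\Pro$ is almost everywhere at least $s>m-1$.
Write $[\omega]_n$ for the cylinder given by the coordinates $1,\dots,n$ of $\omega$.
By the Shannon--McMillan--Breiman theorem and Birkhoff's theorem, $-\frac1n\log\Pro([\omega]_n)$ and $-\frac1n\log\Pro_\omega([\omega]_n)$ both converge almost surely to the entropy of $\Pro$.
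Given $\epsilon>0$ and a typical $\omega$, there are therefore $n_0$ and a set $A$ with $\Pro_\omega(A)>0$ such that
\begin{align*}
\Pro_\omega([\omega']_n)\le\eu^{\epsilon n}\Pro([\omega']_n)\qquad\text{for all }\omega'\in A\text{ and }n\ge n_0.
\end{align*}
For suitable $n=O(\log(1/r))$, cylinders of length $n$ project to sets of diameter less than $r$.
Hence, for small $r$,
\begin{align*}
\Pi_*(\Pro_\omega|_A)(B(\alpha,r))\le r^{-O(\epsilon)}\,\Pi_*\Pro(B(\alpha,2r)).
\end{align*}
For typical $\omega$, the lower local dimension of $\Pi_*\Pro$ is at least $s$ at $\Pi_*\Pro_\omega$-a.e.\ point.
If $\epsilon$ is small, the non-zero measure $\Pi_*(\Pro_\omega|_A)$ thus has lower local dimension greater than $m-1$ almost everywhere.
It cannot be carried by a hyperplane.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:timesb}}]
Take $\phi_e(\alpha)=(\alpha+e)/b$ for $0\le e<b$, and let $\Pro$ be the natural extension of $\mu$.
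Then $\Pi_*\Pro=\mu$ has dimension $h(\mu)/\log b>0$.
\end{proof}

\subsection{Two Counterexamples}
Both processes below are stationary, ergodic, finitely valued and uniformly expanding on Grassmannians, and for both the trajectory of every point is almost surely infinite.
Each therefore shows that Theorem~\ref{thm:PS} does not extend literally to ergodic increments.

\begin{example}[Conditioning on the past is needed]\label{ex:sturm}
Let $m=1$ and $\phi_e(\alpha)=(\alpha+e)/2$ for $e\in\{0,1\}$.
These maps can be regarded as elements of $\SL_2(\R)$.
Let $\beta$ be an irrational number such that $q\beta$ is within $q^{-4}$ of an integer for an infinite set $\mathcal Q$ of positive integers $q$.
Let $\Pro$ be the law of $\omega_n=\one_{[0,1/2)}(\theta+n\beta\bmod1)$, with $\theta$ uniform on the circle.
The sequence $(\omega_n)_{n\ge1}$ determines $\theta$, so $\Pi_*\Pro$ is non-atomic.
By Lemma~\ref{lem:linear}, the process is uniformly expanding on Grassmannians.

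If a trajectory is finite, then for some $j$ infinitely many of the maps $\phi_{\omega_{j+1}}\dotsm\phi_{\omega_n}$ lie in one discrete group.
They then have a common fixed point, for otherwise the group would contain a non-trivial translation, and hence arbitrarily small ones.
This point is rational and equals $\Pi(T^j\omega)$, which is a null event.
So every trajectory is almost surely infinite.
As noted above, that of $x_0$ never visits a point twice.

The probability that $\omega_{n+q}\ne\omega_n$ for some $1\le n\le q^2$ is at most $2q^{-2}$ for $q\in\mathcal Q$.
Almost surely, for all large $q\in\mathcal Q$, the number $\Pi(\omega)$ is therefore within $2^{-q^2}$ of a fraction with denominator $2^q-1$.
By \eqref{flow}, the unimodular lattice $g_nx_0$ then contains a non-zero vector of length $O(2^{n/2+q-q^2}+2^{q-n/2})$.
This tends to $0$ uniformly for $4q\le n\le q^2$.
Thus the empirical measures at the times $q^2$ lose all their mass.
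\end{example}

\begin{example}[Infinite trajectories need not equidistribute]\label{ex:rotation}
Let $G=\SL_2(\R)$ and $\Gamma=\SL_2(\Z)$, and let $h$ be a rotation of infinite order.
A random block consists of $k$ letters $h$, then $k$ letters $h^{-1}$, and then one letter chosen uniformly from a finite symmetric generating set of $\Gamma$.
Here $k\ge1$ has probability $2^{-k}$.
Let $(Y_n)_n$ be the stationary concatenation of i.i.d.\ blocks.

Given the past and the rest of the current block, the products over the subsequent blocks form a simple random walk on $\Gamma$.
That walk is uniformly expanding on Grassmannians by \cite[Proposition~2.6]{PS}.
The block lengths have finite mean, and within a block the product only changes by a rotation.
Hence (E) holds.

No non-trivial power of $h$ lies in a discrete subgroup, so $h$ has no periodic point in $X$.
Since $k$ takes arbitrarily large values, every trajectory is almost surely infinite.
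But with positive probability a block begins at time $1$, and then the trajectory of the identity coset $x_0$ stays on the circle $\mathrm{SO}_2(\R)x_0$.
\end{example}

\end{document}
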